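\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\heading}[1]{\bigskip\noindent{\large\textbf{#1}}\par\nopagebreak\medskip}
\title{Generic properties of Lagrangians below the critical level:\\ periodic orbits and horseshoes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study a Tonelli Lagrangian on a closed manifold of any dimension $n\geq2$, at an energy below the Ma\~n\'e critical value of the universal cover. For a $C^\infty$ generic potential, the energy level contains infinitely many hyperbolic periodic orbits. If the Lagrangian is reversible, as for every natural mechanical system, an open and dense set of potentials gives a transversal homoclinic orbit, and hence positive topological entropy. The main step involves no perturbation: under a compactness condition, such a level cannot have finitely many periodic orbits, all of them hyperbolic. The obstruction is arithmetic. It compares two estimates for the power of a large prime that divides the value of an equivariant cohomology class on the constant loops.
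\end{abstract}

\section{Introduction}

This paper shows that a generic energy level below the critical value is rich in periodic orbits, in every dimension. We fix a Tonelli Lagrangian on a closed manifold and, following Ma\~n\'e~\cite{Ma}, perturb it only by adding potentials that are small in the $C^\infty$ topology.

The Kupka--Smale theorem of Oliveira~\cite{Ol} describes the periodic orbits and the homoclinic intersections of a generic level on a surface, at any energy. Its nondegeneracy part was carried to higher dimensions in~\cite{RR,AB,Be}. These theorems do not say that the objects they describe exist. We prove that they do. Generically there are hyperbolic periodic orbits of arbitrarily large period (Theorem~\ref{periodic}), and for reversible Lagrangians there is a horseshoe (Theorem~\ref{horseshoe}). In particular, Newton's equation in a generic potential well of $\R^n$, $n\ge2$, has positive entropy at a given energy.

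The proofs have three parts. The Bifurcation Lemma (Lemma~\ref{bifurcation}) turns a nonhyperbolic orbit into a long hyperbolic one. The Obstruction Theorem (Theorem~\ref{obstruction}) excludes levels with finitely many orbits, all hyperbolic. The Homoclinic Lemma (Lemma~\ref{homoclinic}) attaches a homoclinic orbit to any long hyperbolic orbit.

Below the critical value, Contreras~\cite{Co1} proved that almost every level has a periodic orbit. On surfaces, almost every level between $e_0=\max_xE(x,0)$ and the critical value has infinitely many~\cite{AMMP,AM}. In higher dimensions, generic infinitude is known for closed geodesics of simply connected manifolds~\cite{Hi,Ra}, for convex hypersurfaces~\cite{Ek}, and for star-shaped hypersurfaces of $\R^{2n}$ with $n$ even~\cite{Vi}. On the standard contact sphere, one hyperbolic orbit forces infinitely many orbits under an index assumption~\cite{CGGM}. We make no assumption on indices, on the parity of $n$, or on the topology of the manifold.

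Horseshoes in arbitrary dimension were obtained by $C^2$ small perturbations, by Contreras~\cite{Co2} for geodesic flows and by Contreras, Miranda and Perona~\cite{CMP} for energies above $e_0$. Smoothly small perturbations are known to suffice near a nonhyperbolic orbit in those settings~\cite{Co2,CMi,CMP}, and near a minimal closed geodesic~\cite{CMa}. For a reversible Lagrangian all subcritical energies lie below $e_0$, where these results do not apply.

The main obstacle is a level with finitely many orbits, all hyperbolic. Their mean indices are integers that no small perturbation changes, so the resonance identities of~\cite{Ek,Vi} may hold on an open set. For a potential well of odd dimension, even the rational Morse inequalities can be satisfied by orbits of index $1$ and $2$. We exclude this by evaluating integral $S^1$-equivariant cohomology classes on the constant loops. Iterating loops $p$ times produces a class whose value has $p$-adic valuation at most $s-(n-1)/2$, for a certain integer $s$. Hyperbolicity forces the valuation to be at least $s$.

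Several tools are borrowed. Actions of $\Z/p$ on loops were used for multiplicity problems by Hingston~\cite{Hi} and Shelukhin~\cite{Sh}, and Lemma~\ref{extension} is a form of the localization theorem~\cite{tD}. Lemma~\ref{loss} is a Lagrangian counterpart of uniform vanishing in symplectic homology~\cite{GS}, proved by inserting loops in the manner of Bangert~\cite{Ba}. The Homoclinic Lemma combines Struwe's monotonicity argument~\cite{St} with the idea, used in~\cite{CMa}, of penalizing the time spent away from an orbit.

\section{The Periodic Orbit and Horseshoe Theorems}

Let $M$ be a closed connected manifold of dimension $n\geq2$. Let $L:TM\to\R$ be a smooth Tonelli Lagrangian, that is, superlinear with $L_{vv}>0$, and let $E=L_v\cdot v-L$ be its energy. The critical value of the universal cover is
$$c_u(L)=\inf\Big\{k:\ \int_\gamma (L+k)\,dt\geq0\ \text{ for all contractible closed curves }\gamma\Big\}.$$
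We call $L$ \emph{reversible} if $L(x,-v)=L(x,v)$. In that case $c_u(L)=\max_xE(x,0)$.

Fix $k\in\R$. The potentials for which the level $k$ is nontrivial and subcritical form the open set
$$\mathcal U(k)=\{f\in C^\infty(M):\ \min E_{L+f}<k<c_u(L+f)\}.$$
By Sard's theorem, $k$ is a regular value of $E_{L+f}=E-f$ for an open and dense set of potentials.

Unless stated otherwise, orbits have energy $k$. A periodic orbit is \emph{prime} if it is taken with its minimal period. Its \emph{action} is $\int(L+k)\,dt$, and its \emph{trace} is its projection to $M$. Let $P_\gamma$ be the linearized Poincar\'e map of $\gamma$ within the level, and let $h(\gamma)$ be the number of its eigenvalues of modulus one, counted with multiplicity. The orbit is \emph{nondegenerate} if $1$ is not an eigenvalue, and \emph{hyperbolic} if $h(\gamma)=0$.

\begin{theorem}\label{periodic}\textnormal{(Periodic Orbit Theorem)}
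For a residual set of $f\in\mathcal U(k)$, the level $k$ of $L+f$ contains hyperbolic prime periodic orbits of arbitrarily large period.
\end{theorem}

\begin{theorem}\label{horseshoe}\textnormal{(Horseshoe Theorem)}
Let $L$ be reversible. For an open and dense set of $f\in\mathcal U(k)$, the level $k$ of $L+f$ contains a hyperbolic periodic orbit with a transversal homoclinic orbit. In particular, the flow on this level has positive topological entropy, and its number of periodic orbits grows at least exponentially with the period.
\end{theorem}

Placing a potential well inside a large torus gives the following case.

\begin{corollary}
Let $V\in C^\infty(\R^n)$, $n\geq2$, with $\{V\leq k\}$ compact and $\min V<k$. There are arbitrarily $C^\infty$ small functions $f$ such that $\ddot x=-\nabla(V+f)$ has a transversal homoclinic orbit of energy $k$.
\end{corollary}

We say that the level $k$ is \emph{tame} if it is regular and there is $\kappa>0$ such that every periodic orbit of period $T$, with energy in $[k-\kappa,k+\kappa]$, satisfies $|\int_0^T(L+k)\,dt|\geq\kappa T$.

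Every regular level of a reversible Lagrangian is tame, with positive actions. To see this, let $H$ be the Hamiltonian and $V(x)=H(x,0)$. We have $p\cdot H_p>0$ for $p\neq0$, while $\frac{d}{dt}\,p(\nabla V)=-|\nabla V|^2<0$ at the points of the level with $p=0$. So $p\cdot H_p-\varepsilon\frac d{dt}\,p(\nabla V)$ is positive near the level for small $\varepsilon>0$. Its integral over a periodic orbit of energy $e$ is $\int(L+e)\,dt$. The resulting $\kappa$ is uniform under small changes of the potential.

\begin{theorem}\label{obstruction}\textnormal{(Obstruction Theorem)}
Let $\min E<k<c_u(L)$, and let the level $k$ be tame. If it has only finitely many prime periodic orbits, then one of them is not hyperbolic.
\end{theorem}

From the Kupka--Smale theory we use only Bernard's theorem~\cite{Be}: for a residual set of potentials, all prime periodic orbits of energy $k$ are nondegenerate.

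\section{Proofs of the main results}

Throughout, $\min E<k<c_u(L)$ and $k$ is a regular value. Theorem~\ref{obstruction} is proved in Section~\ref{sec4}.

\heading{The free period action}

As usual, we change $L$ at large velocities so that it is quadratic at infinity. This can be done without affecting the levels near $k$ or the inequality $k<c_u$. On $\M=W^{1,2}(\R/\Z,M)\times(0,\infty)$ put
$$\A(x,T)=T\int_0^1\big(L(x,\dot x/T)+k\big)\,ds,\qquad \M^a=\{\A<a\}.$$
The circle $S^1=\R/\Z$ acts on $\M$ by translation of $s$.

We recall three facts from~\cite{Ab,Co1}. The gradient of $\A$ is locally Lipschitz. The critical points of $\A(\cdot,T)$ are the $T$-periodic solutions, and $\partial_T\A=k-E$ at them. A sequence along which $\A$ is bounded, $T$ stays in a compact subset of $(0,\infty)$ and $\nabla_x\A\to0$ has a convergent subsequence.

The Palais--Smale condition may fail as $T\to\infty$. Tameness replaces it.

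\begin{lemma}\label{field}
Let the level be tame and $a<b$. On the noncritical part of $\{a\leq\A\leq b\}$ there is an invariant, locally Lipschitz vector field $X$ with $d\A(X)=-1$ and the following properties.
\begin{itemize}
\item[i)] For some $T_0$, the function $dT(X)$ is bounded on $\{T\geq T_0\}$, and $X$ is bounded on each set $\{T_0\leq T\leq T'\}$.
\item[ii)] If $0\notin[a,b]$, the critical set is compact, $dT(X)>0$ where $T$ is small, and $X$ is bounded wherever $T$ is bounded and the distance to the critical set is bounded below.
\end{itemize}
\end{lemma}
\begin{proof}
Decrease $\kappa$ so that no equilibrium has energy within $\kappa$ of $k$, and take $T_0>1+\max(|a|,|b|)/\kappa$. Each of the fields
$$X_1=-\frac{\nabla\A}{|\nabla\A|^2},\qquad X_2=-\frac{\nabla_x\A}{|\nabla_x\A|^2},\qquad X_3=-\frac1{\partial_T\A}\frac\partial{\partial T}$$
satisfies $d\A(X_i)=-1$ where it is defined.

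On $\{T_0-1\leq T\leq T',\ |\partial_T\A|\leq\kappa\}$ the norm of $\nabla_x\A$ is bounded below. Otherwise a limit point would be a periodic orbit that violates tameness. So for $T\geq T_0-1$ we may use $X_2$ where $|\partial_T\A|\leq\kappa$ and $X_3$ where $|\partial_T\A|\geq\kappa/2$. For $T\leq T_0$ we use $X_1$, with one exception. If $0\notin[a,b]$, small periods occur only when $a>0$, since $L$ is bounded below. Then $E\geq L/2-\mathrm{const}$ gives $T\partial_T\A\leq-a/4$ for small $T$, and there we use $X_3$. We glue these fields by cutoffs that depend on $T$ and $\partial_T\A$.
\end{proof}

Along the flow of $X$ the period changes by a bounded amount in bounded time. So on a tame level the usual arguments give the following facts.
\begin{itemize}
\item[(M1)] If $[a,b]$ contains neither $0$ nor a critical value, then $\M^a\subset\M^b$ is an equivariant homotopy equivalence.
\item[(M2)] Let $c\neq0$, and let $\mathcal N$ be a neighborhood of the critical set at level $c$. For some $\varepsilon>0$, a deformation that does not increase $\A$ takes $\M^{c+\varepsilon}\setminus\mathcal N$ into $\M^{c-\varepsilon}$.
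\item[(M3)] Given $a<b$ and $T'$, there are $T''$ and an equivariant deformation taking $\M^b$ into $\M^a\cup\{T<T''\}$. It does not increase $\A$ and is stationary on $\{T\leq T'\}$.
\item[(M4)] Suppose the critical set at level $c\neq0$ consists of nondegenerate circles $\Gamma$. Then $H_*(\M^{c+\varepsilon},\M^{c-\varepsilon})$ is the direct sum of the groups $H_*(\M^c\cup\Gamma,\M^c)$. Each of them is identified by the Thom isomorphism with the homology of $\Gamma$, shifted by the index and twisted by the orientation of the negative bundle.
\end{itemize}
For (M3) only part i) is needed: a point of very large period reaches $\M^a$ before it leaves $\{T\geq T_0\}$. For the local Morse theory in (M4) when $\A$ is not of class $C^2$, see~\cite{AS,Lu}.

\begin{lemma}\label{index}
Let $\gamma$ be a hyperbolic prime orbit of Morse index $d$. Then its iterate $\gamma^m$ lies on a nondegenerate critical circle of index $md$.
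\end{lemma}
\begin{proof}
This is Bott's argument~\cite{Bo} with a free period. Let $Q(\xi,\eta)$ be the second variation of $\int e\,(L(x,\dot x/e)+k)\,dt$ at $(x,e)=(\gamma,1)$, where $e$ is a function of time. For $|\omega|=1$, consider $Q$ on the complex pairs $(\xi,\eta)\in W^{1,2}\times L^2$ that are multiplied by $\omega$ after one period.

By invariance under reparametrization, the pairs $(\varphi\dot\gamma,\dot\varphi)$ lie in the kernel. The map $\varphi\mapsto(\varphi\dot\gamma,\dot\varphi)$ is injective with closed range for every $\omega$. So the quotient forms $Q_\omega$ depend continuously on $\omega$. Every class has a representative with $\eta=0$ if $\omega\ne1$, and with $\eta$ constant if $\omega=1$. Hence $Q_\omega$ is Fredholm of finite index, and $Q_1$ is the Hessian of $\A$ modulo the circle direction.

The kernel of $Q_\omega$ is $\ker(P_\gamma-\omega)=0$, so its index equals $d$ for all $\omega$. The corresponding form for $\gamma^m$ is the direct sum of the $Q_\omega$ with $\omega^m=1$.
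\end{proof}

\begin{lemma}\label{loss}
There is $C>0$, uniform under small changes of the potential, such that
$H_*(\M^b,\M^a)\to H_*(\M^{b+C},\M^{a+C})$
is zero for all $a<b$ and all coefficients.
\end{lemma}
\begin{proof}
Since $k<c_u$, some contractible closed curve has negative action. Going to it, repeating it many times and coming back, we get a contractible loop of action less than $-1$ through any given point. So $M$ is covered by finitely many balls $B$ with the following property. For $q\in B$ there is a path of loops based at $q$, depending continuously on $q$, from the trivial loop of period $0$ to a loop of action less than $-1$. Let $C_0$ bound the actions along all these paths.

For $V\subset M$ open, write $\M_V=\{x(0)\in V\}$. Appending the above loops at $x(0)$ deforms $\M_B$. The deformation keeps $x(0)$ fixed, raises $\A$ by at most $C_0$, and ends by lowering $\A$ by at least $1$. Repeating it more than $b-a$ times pushes $\M_B^b$ into $\M_B^a$, and $\A$ never rises by more than $C_0$. So the third group in the exact sequence
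$$H_*(\M_V^b,\M_V^a)\to H_*(\M_{V\cup B}^b,\M_{V\cup B}^a)\to H_*(\M_B^b,\M_B^a\cup\M_{B\cap V}^b)$$
maps to zero when $a$ and $b$ are raised by $C_0$. By induction on the number of balls, we may take $C$ equal to $C_0$ times this number.
\end{proof}

\heading{The Bifurcation Lemma}

Let $\Theta$ be the union of the traces of finitely many compact orbit segments. Each segment has a \emph{clean arc}, that is, a subarc near which $\Theta$ is a single embedded arc. Indeed, away from the finitely many points of zero velocity, $\Theta$ is locally a finite union of embedded arcs. Near each point of an open and dense subset of our segment, each of these arcs either misses the segment or coincides with it.

Let $W$ be the squared distance to a clean arc, multiplied by a bump function. Then $W\geq0$ and $W|_\Theta=0$, so the segments remain orbits of $L+\varepsilon W$. Let $\xi$ be the projection of a linearized solution along the segment, tangent to the level and not a multiple of the flow direction. Then
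\begin{equation}\label{positive}
\int d^2W(\xi,\xi)\,dt>0.
\end{equation}
Otherwise $\xi=\lambda(t)\dot\gamma$ on an interval, and tangency to the level gives $\dot\lambda\,L_{vv}(\dot\gamma,\dot\gamma)=0$.

Let $\gamma$ be a prime orbit. Take a section $\{x_1=0\}$ through a point of a clean arc of its trace. In suitable linear symplectic coordinates, the Poincar\'e map has a generating function of mixed type, which depends smoothly on the potential. Summing over $m$ returns gives a function $G_m$ of sequences $(z_i)_{i\in\Z/m}$ near $0$. It has these standard properties.
\begin{itemize}
\item It is invariant under the cyclic shift. Its critical points are the periodic orbits $\beta$ near $\gamma^m$, and its critical values are their actions.
\item At a critical point, the Hessian determinant has the sign of $\det(I-P_\beta)$, up to a fixed sign.
\item Its derivative in the direction of a potential $g$ is the sum of the integrals of $g$ over the $m$ orbit segments.
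\end{itemize}

For $L+\varepsilon W$ and $|\omega|=1$, let $B_\varepsilon(\omega)$ be the Hessian at $0$ on the complex sequences with $z_{i+1}=\omega z_i$. It is degenerate exactly when $\omega$ is an eigenvalue of the linearized Poincar\'e map $P_\varepsilon$ of $\gamma$. By~\eqref{positive},
\begin{equation}\label{monotone}
\partial_\varepsilon B_\varepsilon(\omega)\ \text{ is positive definite.}
\end{equation}
In particular, a small potential makes any given prime orbit nondegenerate.

\begin{lemma}\label{sard}
Let $g\geq0$ be a potential and $c\in\R$. For almost every small $t$, the Lagrangian $L+tg$ has no periodic orbit of action $c$ along which $\int g\,dt>0$.
\end{lemma}
\begin{proof}
Near such an orbit $\partial_tG_m>0$, so $\{G_m=c\}$ is a graph $t=\tau(z)$. The orbits in question are critical points of $\tau$. We apply Sard's theorem in countably many such neighborhoods.
\end{proof}

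\begin{lemma}\label{bifurcation}\textnormal{(Bifurcation Lemma)}
Let $\gamma$ be a nondegenerate prime orbit with $h(\gamma)>0$. After adding an arbitrarily small potential, there is a nondegenerate prime orbit $\beta$, of arbitrarily large period, with $h(\beta)<h(\gamma)$.
\end{lemma}
\begin{proof}
Let $\omega_0$ be an eigenvalue of modulus one. By~\eqref{monotone}, for small $\varepsilon_1>0$ the forms $B_{\pm\varepsilon_1}(\omega_0)$ are nondegenerate and have different indices. The same holds for $\omega$ near $\omega_0$. So for every large prime $m$ there is $|\varepsilon_0|<\varepsilon_1$ such that a primitive $m$-th root of unity is an eigenvalue of $P_{\varepsilon_0}$. Replace $L$ by $L+\varepsilon_0W$. The orbit $\gamma$ is still nondegenerate, and $h(\gamma)$ has not increased.

Put $G=G_m$ and $c=G(0)$. Fix a small closed ball $B$ centered at $0$. For all nearby potentials, the continuation of $0$ is the only critical point in $B$ fixed by the shift, and every critical point in $B$ has linearized Poincar\'e map close to $P_\gamma^m$.

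We first build an isolating neighborhood. Let $g\geq0$ vanish exactly on a closed neighborhood $U$ of the trace of $\gamma$. Since the section meets a clean arc, $0$ is the only critical point in $B$ whose orbit lies over this trace. So, if $U$ is thin, the critical points in $B$ whose orbits lie over $U$ are interior to $\frac12B$. Add a small multiple of $g$ given by Lemma~\ref{sard}. Now all critical points in $B$ with value $c$ are interior to $\frac12B$. Choose $\delta$ small, with $c\pm\delta$ regular values. The gradient is bounded below on $(B\setminus\frac12B)\cap\{|G-c|\leq\delta\}$, independently of small $\delta$, so no gradient line in $\{|G-c|\le\delta\}$ crosses this shell. Hence $\mathcal N=B\cap\{|G-c|\leq\delta\}$ is a shift-invariant isolating neighborhood. Its Conley index is the same for all nearby potentials.

Add $\pm\tau W$ with $\tau$ small. Then use Bernard's theorem to add, in each case, a much smaller potential that makes all critical points in $\mathcal N$ nondegenerate. By~\eqref{monotone}, the fixed critical point has different indices $j_+$ and $j_-$ in the two cases. The eigenvalues of its Poincar\'e map near $1$ are $m$-th powers of nonreal conjugate pairs, so they contribute a positive factor to $\det(I-P^m)$. Hence $j_+\equiv j_-\pmod 2$.

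Suppose that in both cases all critical points in $\mathcal N$ had this parity. The Morse inequalities would then be equalities, so the number of critical points of index $j_+$ would be the same in both cases. But this number is $1$ modulo $m$ in one case and $0$ modulo $m$ in the other.

So in one case there is a critical point of the other parity. It is a nondegenerate prime orbit $\beta$, with period close to that of $\gamma^m$. The sign of $\det(I-P_\beta)$ is determined by the parity of the number of eigenvalues in $(1,\infty)$. Therefore one of the eigenvalues of $P_\beta$ that come from the unit circle lies in $(1,\infty)$, and $h(\beta)<h(\gamma)$.
\end{proof}

\heading{Proof of the Periodic Orbit Theorem}

Fix $T_*$. The potentials with a hyperbolic prime orbit of period greater than $T_*$ form an open set, and it suffices to show that this set is dense. Suppose it misses a nonempty open set $\mathcal V\subset\mathcal U(k)$. We may assume that $k$ is regular for all potentials in $\mathcal V$.

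For potentials in $\mathcal V$, every nondegenerate prime orbit is hyperbolic. Otherwise repeated use of Lemma~\ref{bifurcation} would give a long hyperbolic orbit. Moreover, every prime orbit has period at most $T_*$, because any prime orbit can be made nondegenerate without changing its period.

By Bernard's theorem, choose $f\in\mathcal V$ with all prime orbits nondegenerate, hence hyperbolic. By compactness they are finitely many, and for small constants $s$ the prime orbits of $L+f+s$ are exactly their continuations. The derivative of each action with respect to $s$ is the period. So for some small $s$ all these actions are nonzero. Adding a constant is the same as changing the energy, so the level $k$ of $L+f+s$ is tame. This contradicts Theorem~\ref{obstruction}.\hfill$\square$

\heading{Proof of the Horseshoe Theorem}

Let $L$ be reversible. The existence of a transversal homoclinic orbit is an open property. On a small open set of potentials with regular level, the constants $\kappa$ and $C$ are uniform. By Theorem~\ref{periodic}, some potential in this set has a hyperbolic prime orbit of period greater than $(C+1)/\kappa$. So the theorem follows from the next lemma.

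\begin{lemma}\label{homoclinic}\textnormal{(Homoclinic Lemma)}
Let $L$ be reversible, and let $\gamma$ be a hyperbolic prime orbit of action $A>C+1$. After adding an arbitrarily small potential that vanishes near its trace, $\gamma$ has a transversal homoclinic orbit.
\end{lemma}
\begin{proof}
Let $\bar\gamma$ be the reversed orbit, which may equal $\gamma$, and let $Z=\gamma\cup\bar\gamma$. By reversibility, $Z$ contains every orbit lying over the trace of $\gamma$. Since $Z$ is an isolated invariant set, it also contains every orbit lying over a thin closed neighborhood $U$ of the trace. Let $g\geq0$ be a small potential with zero set $U$. For $t\in[0,1]$, the action of $L+tg$ is $\A_t=\A+t\Phi$, where $\Phi(x,T)=T\int g(x)\,ds\geq0$. Put $S=2C+3$.

\emph{Step 1. For every large $m$ there are $t_m\in[0,1]$ and a periodic orbit $\beta_m$ of $L+t_mg$, not contained in $Z$, with $\Phi(\beta_m)\leq S$ and action within $C+1$ of $c=mA$.}

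Let $\Gamma$ be the circle of $\gamma^m$. Near $\Gamma$ the functionals $\A_t$ coincide. So there are nonzero classes $\xi\in H_*(\M_t^c\cup\Gamma,\M_t^c;\F_2)$ that correspond to each other under the inclusions $\M_{t'}^c\subset\M_t^c$, $t'>t$. Define
\begin{align*}
a(t)&=\inf\{a\leq c:\ \xi\text{ lifts to }H_*(\M_t^c\cup\Gamma,\M_t^a)\},\\
b(t)&=\inf\{b>c:\ \xi\text{ vanishes in }H_*(\M_t^b,\M_t^c)\}.
\end{align*}
Both functions are nondecreasing. We have $a(t)<c$, because chains are compact. By Lemma~\ref{sard}, for almost every $t$ the only critical circles at level $c$ are those of $\gamma^m$ and $\bar\gamma^m$, and then $b(t)>c$ by (M4).

By Lemma~\ref{loss}, $a(t)<c-C$ implies $b(t)\leq c+C+1$. So either $b$ on $[0,\frac12]$ or $a$ on $[\frac12,1]$ takes values in an interval of length $C+1$ containing $c$. Call this function $\lambda$. There is $t$ with $\lambda(t)\neq c$ and $\lambda'(t)<S$.

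Suppose that all critical points of $\A_t$ at level $\lambda(t)$ had $\Phi>S$. For $t'>t$, the points of $\M_{t'}^{\lambda(t)+S(t'-t)}$ with $\Phi>S$ already lie in $\M_t^{\lambda(t)}$. If $t'$ is close to $t$, the other points are deformed into $\M_t^{\lambda(t)}$ by (M2). A compact chain in $\M_t^{\lambda(t)}$ lies in a strictly lower sublevel, so the definition of $\lambda(t)$ forces $\lambda(t')\geq\lambda(t)+S(t'-t)$. This contradicts $\lambda'(t)<S$.

So there is a critical point at level $\lambda(t)$ with $\Phi\leq S$. It is not in $Z$, because $0<|\lambda(t)-mA|<A$.

\emph{Step 2. For some $t$, there is an orbit homoclinic to $\gamma$ or to $\bar\gamma$, or there are heteroclinic orbits between them in both directions.}

Assume $t_m\to t$. The periods of $\beta_m$ tend to infinity, so every limit $\beta$ of time translates of the $\beta_m$ satisfies $\int_\R g(\beta)\,dt\leq S$. The limit sets of $\beta$ then lie over $U$. Hence $\beta$ is asymptotic to an orbit of $Z$ in each time direction.

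Each $\beta_m$ leaves a fixed isolating neighborhood of $Z$, so some limit is not in $Z$. If this limit is homoclinic, we are done. Otherwise it goes, say, from $\gamma$ to $\bar\gamma\neq\gamma$. Then $\beta_m$ passes arbitrarily close to both orbits. Start at a point very close to $\bar\gamma$, and follow $\beta_m$ until it first enters a fixed small neighborhood of $\gamma$. The time needed tends to infinity. A limit taken at these entrance times is not in $Z$ and is backward asymptotic to $\bar\gamma$. It is either homoclinic to $\bar\gamma$ or heteroclinic from $\bar\gamma$ to $\gamma$.

\emph{Step 3. Transversality.}

Choose a clean arc on each of the one or two connecting orbits, outside the trace of $\gamma$. Only compact parts of these orbits pass near such an arc. Let $W$ be the sum of the corresponding potentials, supported away from the trace of $\gamma$. The orbits persist for $L+tg+\varepsilon W$.

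Along a connecting orbit, and modulo the flow direction, the tangent space of the unstable manifold is a path of Lagrangian subspaces parametrized by $\varepsilon$. Its crossing form with the tangent space of the stable manifold is $\pm\int d^2W(\xi,\xi)\,dt$, which is definite by~\eqref{positive}. Regular crossings are isolated~\cite{RS}, so the connections are transversal for small $\varepsilon\neq0$. The inclination lemma and reversibility now give a transversal orbit homoclinic to $\gamma$.
\end{proof}

\section{Proof of the Obstruction Theorem}\label{sec4}

Suppose that the level is tame and that its prime orbits are finitely many and hyperbolic. These properties pass to the orientation cover, so we assume that $M$ is oriented.

By tameness no action is zero. The \emph{slope} of a prime orbit of index $d$ and action $A$ is $\sigma=d/A$. By Lemma~\ref{index} and (M4), an iterate of action $c$ contributes to homology only in the degrees $\sigma c$ and $\sigma c+1$. So in a window of bounded length around a level $c$ with $|c|$ large, different slopes contribute in degrees that are far apart. We refer to this as \emph{separation}.

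\begin{lemma}
All actions are positive.
\end{lemma}
\begin{proof}
Suppose $A<0$ for some prime orbit, of index $d$. Put $c=mA$ and $q=md$ with $m$ large, and let $\xi\in H_q(\M^{c+\varepsilon},\M^{c-\varepsilon};\F_2)$ be the class of its $m$-th iterate. We show that $\xi$ lifts to the pair $(\M^{c+\varepsilon},\M^{c-\varepsilon-C})$ and survives in $(\M^{c+\varepsilon+C},\M^{c-\varepsilon})$. This contradicts Lemma~\ref{loss}.

Let $d>0$. Circles of the same slope have index greater than $q$ at lower levels, and less than $q$ at higher levels. By separation,
$$H_{q-1}(\M^{c-\varepsilon},\M^{c-\varepsilon-C})=0=H_{q+1}(\M^{c+\varepsilon+C},\M^{c+\varepsilon}),$$
which gives both claims. If $d=0$, then $\xi$ is a new path component, and it lifts trivially. It survives because no circle in the window has index $1$.
\end{proof}

Put $X_a=(\M^a,\M^{-1})$ for $a>0$. By (M1), the level $-1$ can be replaced by any negative level. So Lemma~\ref{loss} shows that $H_*(X_a)\to H_*(X_{a+C})$ is zero.

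Let $0\leq\sigma_1<\dots<\sigma_r$ be the slopes. We call $a>0$ \emph{admissible} if it is not a critical value and no $\sigma_ia$ is a positive integer. Let $D_i(a)$ be the one of the two integers $\lfloor\sigma_ia\rfloor$, $\lfloor\sigma_ia\rfloor+1$ that has the parity of $n$. We set $D_0=-\infty$ and $D_{r+1}=+\infty$.

\begin{lemma}\label{bands}
For all large admissible $a$, the group $H_*(X_a;\Z)$ is finitely generated, and the following holds for every field $\F$. If $j\equiv n\pmod2$ and $H^j(X_a;\F)\neq0$, then $j=D_i(a)$ for some $i$.
\end{lemma}
\begin{proof}
Enlarge $C$ slightly so that $a\pm C$ are regular values. The group $H_j(X_a)$ is a subgroup of $H_j(\M^a,\M^{a-C})$, which gives finite generation. Over $\F$, it also gives $\sigma_ia-O(1)\leq j\leq\lfloor\sigma_ia\rfloor+1$ for some $i$. Moreover $H_j(X_a)$ is a quotient of $H_{j+1}(\M^{a+C},\M^a)$. By separation only the slope $\sigma_i$ contributes to the latter group, so $j\geq\lfloor\sigma_ia\rfloor$.
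\end{proof}

A \emph{step} of the slope $\sigma_i>0$ is a level $q/\sigma_i$, where $q\geq1$ is an integer and $q\not\equiv n\pmod2$. At such a step $D_i$ jumps from $q-1$ to $q+1$, and it is constant between steps. If there are $s$ steps of $\sigma_i$ below $a$, then
\begin{equation}\label{count}
D_i(a)\leq2s+1.
\end{equation}

\heading{Equivariant classes}

We use normalized singular cochains. The fundamental simplex of $S^1$ defines an operator $\Delta$ of degree $-1$, with $\Delta^2=0$ and $d\Delta+\Delta d=0$. The complex $(C^*(X)[u],\,d+u\Delta)$, with $\deg u=2$, computes the Borel cohomology $H^*_{S^1}(X)$; see~\cite{Jo}.

We only need degrees with the parity of $n$, and we omit the powers of $u$. Thus a \emph{cocycle} is a finite sequence $z=(z_j)_{j\equiv n\,(2)}$ of cochains $z_j\in C^j(X)$ with
$$dz_j+\Delta z_{j+2}=0.$$
Its \emph{height} is the largest $j$ with $z_j\neq0$. The classes in $H^D_{S^1}(X)$ are represented by the cocycles of height at most $D$. Subtracting the coboundary of $w\in C^{j-1}(X)$ changes $z_j$ by $-dw$ and $z_{j-2}$ by $-\Delta w$.

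Let $N=\{x:E(x,0)\leq k\}$, which has nonempty interior. A constant loop has action $T(k-E(x,0))$. So the projection to $M$ identifies the homology of the pair of constant loops in $X_a$ with $H_*(M,M\setminus N)$. Let $\zeta$ be a cycle of constant loops that corresponds to the fundamental class of $M$, and put
$$\rho(z)=\langle z_n,\zeta\rangle.$$
This number depends only on the class of $z$ and is preserved by restriction to lower levels. For a class of degree $n+2j$, it is the value on $\zeta\times[\mathbb{CP}^j]$ in the Borel construction.

\begin{lemma}\label{extension}\textnormal{(Extension Lemma)}
\begin{itemize}
\item[i)] For every $a>0$ there is an integral cocycle on $X_a$ with $\rho\neq0$.
\item[ii)] Let $z$ be an integral cocycle on $X_a$ of height at most $n+2j$. Let $p$ be a prime and $0<a'<pa$. There is an integral cocycle $z'$ on $X_{a'}$ with $\rho(z')=e\,p^j\rho(z)$, where $e$ is an integer prime to $p$.
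\end{itemize}
\end{lemma}
\begin{proof}
We begin with ii). Let $\mathcal F\subset\M$ be the fixed set of $\Z/p\subset S^1$. Iteration $p$ times is a homeomorphism $\M\to\mathcal F$ that multiplies $\A$ by $p$. Its inverse is equivariant with respect to the homomorphism $\theta\mapsto p\theta$, which pulls $u$ back to $pu$. So $z$ pulls back to an equivariant class $w$ on $(\mathcal F\cap\M^{pa},\mathcal F\cap\M^{-p})$, with $\rho(w)=p^j\rho(z)$.

We take $-p-1$ as the lower level of $X_{a'}$. By (M3) and excision, it suffices to construct the class on $Y=\M^{a'}\cap\{T<T''\}$, relative to $Y\cap\M^{-p-1}$, for $T''$ large. On $Y$ both $T$ and $T^{-1}\int|\dot x|^2$ are bounded.

Embed $M$ in a Euclidean space, with nearest point projection $\pi$. Let $\Pi x$ be the average of the translates of $x$ by $\Z/p$, and let $Y_\delta\subset Y$ be the set where $\|x-\Pi x\|_\infty<\delta$. For small $\delta$, the map $R(x,T)=(\pi\circ\Pi x,T)$ is an equivariant map $Y_\delta\to\mathcal F$ that fixes the constant loops. The velocity of $\pi\circ\Pi x$ is an average of vectors that differ from the velocities of the translates by a relative error $O(\delta)$. By the convexity and the quadratic growth of $L$,
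$$\A(R(x,T))\leq\A(x,T)+O(\delta)\Big(T+T^{-1}\!\int|\dot x|^2\Big)\le\A(x,T)+O(\delta).$$
So for small $\delta$ the class $R^*w$ is defined on $(Y_\delta,Y_\delta\cap\M^{-p-1})$.

Since $Y$ is bounded in $W^{1,2}$, there is $m_0$ with the following property. Every loop in $Y\setminus Y_\delta$ has a coordinate with a nonzero Fourier coefficient of some order $m\leq m_0$ prime to $p$. The set where one such coefficient is nonzero is open and invariant, and it maps equivariantly to $S^1/(\Z/m)$. Hence $mu$ vanishes on it. Let $O$ be the union of these finitely many sets. The product of the corresponding classes $mu$ has the form $e\,u^\nu$ with $e$ prime to $p$, and it lifts to $H^*_{S^1}(Y,O)$. Since $Y=Y_\delta\cup O$, its product with $R^*w$ extends to $Y$ by excision. This proves ii).

For i), repeat the argument with $\Pi$ the average over all of $S^1$ and $\mathcal F$ the set of constant loops. Take for $w$ the class dual to an interior point of $N$, so that $\rho(w)=1$.
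\end{proof}

\heading{Choice of a slope and a level}

The top component of a cocycle is closed. If it is exact, subtracting a coboundary lowers the height. So, by Lemma~\ref{bands}, a rational cocycle on $X_a$ of height less than $D_{i+1}(a)$ is cohomologous to one of height at most $D_i(a)$.

By Lemma~\ref{extension} i), there is a least index $i(a)\in\{1,\dots,r\}$ such that $\rho$ is nonzero on $H_{S^1}^{D_{i(a)}(a)}(X_a;\Q)$. Restrict a cocycle to a slightly lower level and lower its height as above. By separation, this shows that $i(a)$ is nondecreasing for large $a$. Hence there is an admissible $a_0$ such that Lemma~\ref{bands} and separation hold from $a_0$ on, and $i(a)=i$ is constant for $a\geq a_0$. Since $\rho$ vanishes in heights less than $n$, and $n\ge2$, we have $\sigma_i>0$.

For $\iota\geq i$ and a level $a$, let $c^\iota_1>c^\iota_2>\cdots$ be the steps of $\sigma_\iota$ below $a$, and let $s$ be the number of steps of $\sigma_i$ below $a$. We choose an admissible $a>a_0$ such that
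\begin{equation}\label{order}
c_l^i<c_l^{i+1}<\dots<c_l^r\qquad\text{for }1\leq l\leq s.
\end{equation}
To do so, use Dirichlet's theorem to find a large $a_*$ with every $\sigma_\iota a_*$ within $\varepsilon$ of an even integer. If $n$ is even, take $a$ close to $a_*$. Then $c_l^\iota=a_*-(2l-1)/\sigma_\iota+O(\varepsilon)$. If $n$ is odd, take $a$ just below the steps that cluster at $a_*$. Then $c_l^\iota=a_*-2l/\sigma_\iota+O(\varepsilon)$. In both cases~\eqref{order} holds for small $\varepsilon$.

\begin{lemma}\label{divisibility}\textnormal{(Divisibility Lemma)}
Let $p$ be a large prime, and let $a'<pa$ be admissible and close to $pa$. Then $p^s$ divides $\rho(z')$ for every integral cocycle $z'$ on $X_{a'}$.
\end{lemma}
\begin{proof}
We require that $p$ be odd and larger than the indices of all prime orbits, and that $a_0<pc_l^\iota<a'$ for all $\iota\geq i$ and $l\leq s$. We also require that $H^*_{S^1}(X_{a_0};\Z)$ have no $p$-torsion in degrees up to $D_r(a_0)+1$. This is possible because these groups are finitely generated.

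For an integral cocycle $y$ and $l\geq1$, let $\hgt_l(y)$ be the largest $j$ such that $y_j$ is not divisible by $p^l$. Thus $\hgt_1\leq\hgt_2\leq\cdots$, and we put $\hgt_0=-\infty$. For admissible $b\in[a_0,a']$ and $1\le l\leq s$, let $\iota(l,b)$ be the largest $\iota\geq i$ with $pc_l^\iota<b$. If there is none, put $\iota(l,b)=i-1$. This index is nondecreasing in $l$. It equals $r$ at $b=a'$ and $i-1$ at $b=a_0$.

We prove, for decreasing $b$, that the restriction of $z'$ to $X_b$ is cohomologous to an integral cocycle $y$ with
\begin{equation}\label{claim}
\hgt_l(y)\leq D_{\iota(l,b)}(b)\qquad\text{for }1\leq l\leq s.
\end{equation}

\emph{Lowering a height.} Suppose $j=\hgt_l(y)>\hgt_{l-1}(y)$. Then $y_j/p^{l-1}$ is an integral cochain that is closed modulo $p$. If it equals $dw$ modulo $p$, subtract the coboundary of $p^{l-1}w$. This lowers $\hgt_l$ and raises no other $\hgt_{l'}$. By Lemma~\ref{bands}, the move is possible whenever $j$ is none of the numbers $D_\iota(b)$. Applying it for $l=1,2,\dots,s$ in turn, we see that~\eqref{claim} follows from the weaker bounds
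\begin{equation}\label{weak}
\hgt_l(y)<D_{\iota(l,b)+1}(b)\qquad\text{for }1\leq l\leq s.
\end{equation}
These bounds are trivial for $b=a'$.

\emph{Passing to a lower level.} Assume~\eqref{claim} at $b_+$. Let $b_-<b_+$ be so close that at most one nonadmissible level lies between them, and write $X_\pm=X_{b_\pm}$. If $\iota(l,b_-)=\iota(l,b_+)$, then~\eqref{weak} holds for this $l$ at $b_-$, by separation.

Otherwise the level crossed is $pc_l^\iota=q/\sigma_\iota$, where $p\mid q$ and $q\not\equiv n\pmod 2$. By~\eqref{order},
$$\iota(l,b_+)=\iota,\qquad \iota(l,b_-)=\iota-1,\qquad \iota(l-1,b_+)<\iota\ \text{ if } l>1 .$$
Also $D_\iota(b_\pm)=q\pm1$. So we must make $\hgt_l<q-1$ on $X_-$. We have three facts with coefficients in $\F_p$:
$$H^{q+1}(X_-)=0,\qquad H^{q-1}(X_+)=0,\qquad \Delta=0\ \text{ on }H^{q+1}(\M^{b_+},\M^{b_-}).$$
The first two are Lemma~\ref{bands}. For the third, separation shows that only circles of slope $\sigma_\iota$ and index $q$ contribute. Such a circle is an $m$-th iterate with $md=q$ and $d<p$, so $p\mid m$. If its negative bundle is not orientable, it contributes nothing. If the bundle is orientable, then under the Thom isomorphism $\Delta$ acts as it does on $H^1(S^1/(\Z/m))$, that is, as multiplication by $\pm m$.

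By~\eqref{claim}, $y_j$ is divisible by $p^l$ for $j>q+1$, and we can write $y_{q+1}=p^{l-1}v$ and $y_{q-1}=p^{l-1}v'$. Modulo $p$ we have $dv=0$ and $dv'=-\Delta v$.

By the first fact, after subtracting the coboundary of $p^{l-1}$ times a cochain of degree $q$, we may assume that $v\equiv0$ on $X_-$. This preserves~\eqref{claim} at $b_+$. Now $v$ is a relative cocycle modulo $p$. By the third fact, $\Delta v\equiv-dv''$ for a cochain $v''$ that vanishes on $X_-$. Then $v'-v''$ is closed modulo $p$ on $X_+$, and it is exact by the second fact. So on $X_-$ we have $v\equiv0$, and $v'$ is exact modulo $p$. One more lowering move gives $\hgt_l<q-1$.

Several pairs $(l,\iota)$ may occur at the same level. By~\eqref{order}, a larger $\iota$ then comes with a larger $l$. The changes made for the larger pair lie in a distant range of degrees and are multiples of the power $p^l$ of the smaller pair. So the pairs can be treated independently. This proves~\eqref{weak}, and hence~\eqref{claim}, at $b_-$.

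\emph{The level $a_0$.} By~\eqref{claim}, the reduction of $y$ modulo $p^s$ has height at most $D=D_{i-1}(a_0)$. If $D<n$, then $\rho(y)\equiv0$ modulo $p^s$ at once. Otherwise this reduction defines a class in $H^D_{S^1}(X_{a_0};\Z/p^s)$. Since $H^{D+1}_{S^1}(X_{a_0};\Z)$ has no $p$-torsion, the class comes from an integral class of degree $D$. On the latter $\rho$ vanishes, by the minimality of $i$. In both cases $p^s$ divides $\rho(y)=\rho(z')$.
\end{proof}

\heading{End of the proof of Theorem~\ref{obstruction}}

Write $D_i(a)=n+2j$. By the definition of $i$, there is an integral cocycle $z$ on $X_a$ of height at most $n+2j$ with $\rho(z)\neq0$. Take a large prime $p$ that does not divide $\rho(z)$. Lemma~\ref{extension} gives a cocycle $z'$ on $X_{a'}$ such that $\rho(z')$ has $p$-adic valuation exactly $j$. Lemma~\ref{divisibility} then gives $s\leq j$. Together with~\eqref{count},
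$$n+2s\leq n+2j=D_i(a)\leq2s+1 .$$
Hence $n\leq1$, a contradiction.\hfill$\square$

\bigskip
\noindent\textbf{Conjecture:} \textit{Theorem~\ref{horseshoe} holds without reversibility.}

\medskip
Theorem~\ref{periodic} provides long hyperbolic orbits for every Tonelli Lagrangian. On a level that is not tame, however, a long orbit may have small action, and then the argument of Lemma~\ref{homoclinic} does not separate it from its own iterates. We have not been able to handle this case.

\end{document}
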